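\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bw}{\mathbf w}
\newcommand{\q}{\mathsf}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}

\title[Strichartz estimates on random surfaces]{Strichartz estimates with arbitrarily small loss\\ on random surfaces of negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

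\begin{document}
\begin{abstract}
We consider the Schr\"odinger group of a closed surface whose metric has a smooth Gaussian conformal factor. For a suitable covariance we prove that, almost surely on the event that the curvature is negative, the bilinear Strichartz estimate holds on a unit time interval with an arbitrarily small loss in the lower frequency and no loss in the higher one. Hence $e^{it\Delta}$ maps $H^s$ to $L^4_{t,x}$, and the cubic Schr\"odinger equation is uniformly well-posed in $H^s$, for every $s>0$. The proof compares the Laplacian with its perturbations by Gaussian orthogonal matrices, on time scales that increase almost up to the Heisenberg time.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\textbf{Background.}
In the Euclidean plane, the Schr\"odinger group maps $L^2$ to $L^4_{t,x}$. On a closed surface $(X,g)$ waves cannot escape, and one looks instead for the exponents $s$ such that
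\begin{equation}\label{eq:L4}
\|e^{it\Delta}u_0\|_{L^4([0,1]\times X)}\le C\|u_0\|_{H^s}.
\end{equation}
A related problem is to find the $s$ for which the equation
\begin{equation}\label{eq:NLS}
i\partial_tu+\Delta u=|u|^2u
\end{equation}
is \emph{uniformly well-posed} in $H^s$. This means that on each bounded subset of $H^s$, for some $T>0$, the map from smooth data to solutions is uniformly continuous into $C([-T,T];H^s)$.

Burq, G\'erard and Tzvetkov \cite{BGT04} proved that on every surface \eqref{eq:L4} holds with $s=1/4$ and \eqref{eq:NLS} is uniformly well-posed for $s>1/2$. On flat tori any $s>0$ works in both problems, by Bourgain \cite{Bo} and Bourgain--Demeter \cite{BD}, and scaling allows nothing better than $s=0$. On the round sphere the threshold for \eqref{eq:NLS} is $1/4$ \cite{BGT05}. How this threshold depends on the geometry is an open question raised in \cite[Remark 1.2]{BGT05}.

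\medskip
\textbf{The setting: negative curvature.}
The loss on the sphere comes from stable closed geodesics, so one expects much better estimates in negative curvature. The best results in this direction are those of Blair--Huang--Sogge \cite{BHS} and Huang--Sogge \cite{HS}, extended to inhomogeneous estimates by Huang--Quinn \cite{HQ}. They improve on \cite{BGT04} by a power of a logarithm. We know of no closed negatively curved surface for which the literature improves either of the exponents $1/4$ and $1/2$.

The obstacle is the time scale. In unit time, a wave of frequency $\la$ travels a distance of order $\la$. This is the Heisenberg time, at which single eigenvalues are resolved, while the usual parametrices reach distances of order $\log\la$.

\medskip
\textbf{The result: random metrics.}
\emph{We show (Theorem \ref{th:main} and Corollary \ref{cor:main}) that almost every negatively curved metric, for a Gaussian measure of full support on the smooth metrics of a conformal class, behaves like the flat torus: any $s>0$ works in both problems.}

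The theorem says nothing about a given metric, such as one of constant curvature, and the covariance of the measure is not explicit.

We use a technique of Ingremeau and Vogel \cite{IV23}: a weak random perturbation on a mesoscopic scale leaves the WKB expansion on the universal cover unchanged except for its phases, and these decorrelate for geodesics that stay apart. They applied it to Lagrangian states at times $o(\log\la)$. It has since been used for sup norms \cite{IV24} and for spectral statistics \cite{Moy}. Our count of paired geodesics is a crude rigorous form of the encounter picture of Sieber and Richter \cite{SR}. Three ideas come from random matrix theory. We alternately add and remove a Gaussian component, as in the zigzag strategy \cite{CEH}. We bound Gaussian pairings by row and column norms and exploit the smallness of crossings, as in \cite{Bu,BBH}. Our use of polynomial extrapolation is related to the polynomial method of \cite{CGTV}.

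\section{Main results}

\subsection{Random metrics}
Let $(X,g_0)$ be a closed connected smooth surface. Let $(e_k)_{k\ge1}$ be a real orthonormal basis with $-\Delta_{g_0}e_k=\la_k^2e_k$, ordered by frequency, and let $\mathcal E_R$ be the span of the $e_k$ with $\la_k\le R$. We write $g_\varphi=e^{2\varphi}g_0$. Given $\varphi_0\in C^\infty(X;\mathbb R)$ and positive numbers $\sigma_k=O(k^{-\infty})$, we set
\begin{equation}\label{eq:phi}
\varphi=\varphi_0+\sum_k\sigma_k\omega_ke_k,
\end{equation}
with independent standard Gaussians $\omega_k$. The law of $\varphi$ has full support in $C^\infty(X;\mathbb R)$.

\subsection{The main results}
The \emph{frequencies} of a function are the points of its spectral support for $\sqrt{-\Delta}$.

\begin{thm}\label{th:main}
There is a positive sequence $\sigma_k=O(k^{-\infty})$ such that, for every $\varphi_0$, the following holds almost surely. If $g_\varphi$ has negative curvature, then for every $s>0$ there is $C>0$ such that
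\begin{equation}\label{eq:bil}
\|e^{it\Delta}u_0\;e^{it\Delta}v_0\|_{L^2([0,1]\times X)}\le C\min(N_1,N_2)^s\|u_0\|_{L^2}\|v_0\|_{L^2},\qquad \Delta=\Delta_{g_\varphi},
\end{equation}
whenever $u_0$ and $v_0$ have frequencies in $[N_1,2N_1]$ and $[N_2,2N_2]$.
\end{thm}

\begin{cor}\label{cor:main}
For these metrics, \eqref{eq:NLS} is uniformly well-posed in $H^s$ for every $s>0$. Moreover $e^{it\Delta}$ maps $H^s$ to $L^p([0,1]\times X)$ for $2\le p\le\infty$ and $s>\max(0,1-4/p)$. Such metrics are $C^\infty$-dense among the negatively curved metrics of every conformal class.
\end{cor}

Indeed, \cite[Theorem 3]{BGT05} states that \eqref{eq:bil} with exponent $s_0$ implies uniform well-posedness for $s>s_0$. The second claim follows from \eqref{eq:bil} with $u_0=v_0$, by interpolation with the $L^2$ bound and Bernstein's inequality.

\subsection{Ideas of the proof and organization of the paper}
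Near frequency $\la$ we replace the Laplacian by a random matrix $H$, normalized so that waves have unit speed and the mean level spacing is of order $\la^{-1}$. The $L^4$ estimate is then a bound on a tensor product of two resolvents of $H$, at distance $\la^{-1+10\eps}$ from the real axis. Section \ref{sec:model} includes it in a list of bounds, and calls $H$ \emph{good at scale $\eta$} if they hold at distance $\eta$.

Section \ref{sec:WKB} shows that $H$ is good at a scale slightly below $1$. Section \ref{sec:GOE} shows that if $H$ is good at scale $\eta$ and $W$ is an independent matrix from the Gaussian orthogonal ensemble (GOE), then $H+\sqrt\eta\,W$ is good at a smaller scale $\eta/L$. It remains to remove $W$. For this we prove that moments of resolvents are, up to negligible errors, polynomials of bounded degree in the variance of $W$. Their value at variance zero is then controlled by the other values.

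There are two proofs of this fact. For times up to a small power of $\la$, averaging over the phases forces geodesics to come in pairs, and on a pair the two main effects of $W$ cancel (Section \ref{sec:short}). For longer times, the bounds already obtained say that a small part of the random metric has nearly the covariance of $W$, and we exchange one for the other (Section \ref{sec:long}). Section \ref{sec:end} completes the proof.

\subsection{Notations and conventions}
A quantity is \emph{negligible} if it is $O(\la^{-\infty})$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We write $Y\prec Z$ if $|Y|\le\la^aZ$ w.o.p.\ for every $a>0$, uniformly in the parameters. Our matrices and functionals have polynomial size and polynomial Lipschitz constants, so such bounds pass to moments and to suprema over points and spectral parameters.

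We use two standard inequalities \cite{Pi86,Pi03}. Let $g,g'$ be independent standard Gaussian vectors, let $F$ be a smooth function with values in a normed space, and let $Y_i$ be matrices of polynomial size. Then
\begin{gather}
\|F(g)-\E F\|_{L^p}\le\tfrac\pi2\big\|\textstyle\sum_ig_i'\partial_iF(g)\big\|_{L^p},\label{eq:Pisier}\\
\big\|\textstyle\sum_ig_iY_i\big\|\prec\big\|\sum_iY_i^*Y_i\big\|^{1/2}+\big\|\sum_iY_iY_i^*\big\|^{1/2}.\label{eq:NCK}
\end{gather}
Polynomial interpolation also gives, for fixed distinct nodes $s_1,\dots,s_m\in[1/2,1]$,
\begin{equation}\label{eq:extra}
\sup_{[0,1]}|\phi|\le C_m\Big(\max_i|\phi(s_i)|+\sup_{[0,1]}|\phi^{(m)}|\Big).
\end{equation}
Constants $C,c$ in exponents depend only on $g_0$ and on the number $M$ below, unless we say otherwise. Multiplicative constants may depend on all parameters other than $\la$.

\section{The semiclassical model}\label{sec:model}

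\subsection{An estimate at one frequency}
Let $\mathcal M_\la(M,\eps)$ be the set of $\varphi\in\mathcal E_{\la^\eps}$ such that $\|\varphi\|_{C^{10}}\le M$, the curvature of $g_\varphi$ is at most $-1/M$, and its geodesic flow $\Phi^t$ satisfies
\begin{equation}\label{eq:mix}
\Big|\int f_1\circ\Phi^t\,f_2-\int f_1\int f_2\Big|\le M\big(e^{-t/M}+\la^{-1/\eps}e^{Mt}\big)\|f_1\|_{C^1}\|f_2\|_{C^1},\qquad t\ge0,
\end{equation}
for the Liouville probability measure on $SX$. A metric has property $(\mathrm S_\la)$ if
\[
\|e^{it\Delta}u_0\|_{L^4([0,1]\times X)}\le\la^{C\eps}\|u_0\|,\qquad
\|e^{it\Delta}u_0\,e^{it\Delta}v_0\|_{L^2([0,1]\times X)}\le C\|u_0\|\|v_0\|
\]
for all $u_0$ with frequencies within $2\la^{1-2\eps}$ of $\la$ and all $v_0$ with frequencies at most $\la^{1/40}$. Here $C=C(M)$.

\begin{prop}\label{prop:one}
Let $\eps\le\eps_0(M)$, $0<\beta\le\eps/100$, $\la\ge\la_0(M,\eps,\beta)$ and $R=\la^\beta$. Let $g=g_\varphi$ with $\varphi\in\mathcal M_\la(M,\eps)$. Let $V$ be a Gaussian vector in $\mathcal E_R$ with covariance $R^2\,\mathrm{Id}$ and $\|\E V\|_{L^2}\le R^3$. Then $e^{-2V/\la}g$ has property $(\mathrm S_\la)$ with probability at least $1-\la^{-2}$.
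\end{prop}

We work in this setting until Section \ref{sec:last}, but allow any covariance between $R^2/2$ and $R^2$. Geometric notions refer to $g$. Outside an event of probability $e^{-R^2}$ we have $\|V\|_{L^2}\le3R^3$, hence $\|V\|_\infty\le\la^{\eps/20}$. We assume this in all deterministic statements. We fix, in this order,
\[
r=R^{-1/20},\qquad\delta=r^{c},\qquad T_0=\delta^{-c},\qquad T_1=\la^{\beta_1},\qquad L=\la^{\beta_2},
\]
where $c$, then $\beta_1$, then $\beta_2$ are positive and sufficiently small. We also put $r_0=\la^{-1/20}$, $\eta_*=\la^{-1+10\eps}$, and fix a time $t_*>0$ much smaller than the injectivity radius $r_I$.

\subsection{The random matrix}
Set
\[
H_*=-\Delta_g/(2\la),\qquad H_V=H_*+\la^{-1}(VH_*+H_*V),\qquad U(t)=e^{-itH_V}.
\]
Let $I$ be the interval with centre $\la/2$ and radius $\la^{1-\eps}$. Energies in $I$ correspond to speeds $v=1+O(\la^{-\eps})$. Let $\Pi=\mathbf 1_I(H_*)$ and $\cH=\operatorname{Ran}\Pi$. Our matrix is
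\[
H=\Pi H_V\Pi=H_*+Q[V]\ \text{ on }\cH,\qquad Q[q]=\la^{-1}\Pi(qH_*+H_*q)\Pi .
\]
It is real symmetric in a real eigenbasis of $H_*$, and $Q[q]=\Pi q\Pi+O(\la^{-\eps}\|q\|_\infty)$. The density of states is $\varrho=\la\operatorname{Vol}(X)/2\pi$, and we write $\tr=\varrho^{-1}\Tr$ and $\|Y\|_2^2=\tr Y^*Y$.

For $h\in\{r,r_0\}$ and $p\in X$, let $\kappa_p(x)=h^{-3/2}\kappa(d(x,p)/h)$, where $\kappa\in C_c^\infty(-1,1)$ is even and nonnegative. Then
\[
b(x,x'):=\int_X\kappa_p(x)\kappa_p(x')\,dp=b_0(d(x,x'))+O(1)\mathbf 1_{d(x,x')\le2h},
\]
where $hb_0(h\,\cdot)$ is a fixed even bump. We normalize $\kappa$ by $\int_{\mathbb R}b_0=1$, and write $b\circ Y$ for the product of kernels.

We use the usual short-time semiclassical calculus \cite{Zw}. Each derivative of $g$ or $V$ costs at most $\la^{C\eps}$, and each derivative of $\kappa_p$ at most $\la^{1/20+C\eps}$, so all its expansions remain valid. Let $\chi$ be a smooth function of $H_*$, equal to $1$ on $I$ and supported in the interval of twice the radius. We need four facts.
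\begin{itemize}
\item[(F1)] Multiplication by $V$ or $\kappa_p$ changes energies of size $O(\la)$ by at most $\la^{1/4}$, up to negligible errors (iterate commutators with $H_*$). Hence spectral localizations for $H_*$, $H_V$, $H$ and $e^{V/\la}H_*e^{V/\la}$ agree within $\la^{1/2}$, and functions of $H$ and $H_V$ agree on states localized well inside $I$.
\item[(F2)] The kernel of $U(t_*)\chi$ has the WKB form \eqref{eq:WKB} below. The kernel of $U(t)\chi$ is negligible on the diagonal for $\la^{-9/10}\le t\le2t_*$.
\item[(F3)] By Egorov's theorem, $\int_{|t|\le2t_*}\|b\circ(U(t)\chi)-b_0(t)U(t)\chi\|\,dt\le C(h+\la^{-\eps})$.
\item[(F4)] The pointwise Weyl law for $H_*$ holds with remainder $O(\la^{1+C\eps})$.
\end{itemize}

\subsection{Good matrices}
Take $h=r$. Let $q_p$ be $\sqrt{2\pi}$ times the projection of $\kappa_p$ to $\mathcal E_R$, minus its mean. Diagonalizing the covariance, we write $\int q_p\otimes q_p\,dp=\sum_iq_i\otimes q_i$ with finitely many $q_i\in\mathcal E_R$ of mean zero. The projection changes $\kappa_p$ by $O(R^{-2}r^{-6})$ uniformly, and the mean is $O(r^{1/2})$. Therefore
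\begin{equation}\label{eq:fam}
\Big\|\sum c_iq_i\Big\|_{L^2}^2\le Cr|c|^2,\qquad \sum_iQ[q_i]\,Y\,Q[q_i]=2\pi\,\Pi(b\circ Y)\Pi+O(r\|Y\|).
\end{equation}

Let $W$ be a GOE matrix on $\cH$, normalized by $\E\,WYW=\tr Y+\varrho^{-1}Y^{\top}$. We form one family $(A_\alpha)$ of real symmetric matrices with signs $\q s_\alpha$. It consists of the $Q[q_i]$, with sign $+$, and of the coefficients of $W$ in its independent standard Gaussian variables, with sign $-$. The difference of the two covariances is
\[
\Xi=\sum_\alpha\q s_\alpha A_\alpha\otimes A_\alpha .
\]
We identify $\cH\otimes\cH$ with matrices, so that $\Xi Y=\sum\q s_\alpha A_\alpha YA_\alpha$. Let $B:\cH\otimes\cH\to L^2(X)$ be the restriction of kernels to the diagonal, and let $J=\{|E-\la/2|\le10\la^{1-2\eps}\}$.

For any real symmetric $H$ on $\cH$ and $z=E+iy$, put
\[
G=G(z)=(H-z)^{-1},\qquad w=w_z=|G(z)|^{1/2},\qquad\ft(z)=\tr G(z)-i\pi\operatorname{sgn}y .
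\]
For $y>0$ define
\begin{align*}
\q R&=y\Big\|\sum_\alpha(wA_\alpha w)^2\Big\|,&
\q G&=\sup_{|c|=1}\Big\|\sum_\alpha c_\alpha wA_\alpha w\Big\|_2,\\
\q Z&=y\|w(\Xi G)w\|,&\q Z_2&=y^{1/2}\|w(\Xi G)w\|_2,\\
\q X&=y\Big\|\sum_{\alpha,\alpha'}|\alpha'\rangle\langle\alpha|\otimes wA_\alpha GA_{\alpha'}w\Big\|,&
\q D&=y\|(w_z\otimes w_{z'})\,\Xi\,(w_z\otimes w_{z'})\|,
\end{align*}
where $z'=E'+iy$, and
\[
\q S=\Big\|B\int_Jw^2_{E_1+iy}\otimes w^2_{2E-E_1+iy}\,dE_1\,B^*\Big\| .
\]
The quantity $\q S$ controls the $L^4$ norm. The quantities $\q Z,\q X,\q D$ measure how well the family $Q[q_i]$ imitates $W$. Let $\mathbb D_C(\eta)=\{|E-\la/2|\le C\la^{1-2\eps},\ y\ge\eta/C\}$.

\begin{defi}
A random matrix is \emph{good at scale $\eta$} if for every fixed $C$ and all $z,z'\in\mathbb D_C(\eta)$,
\begin{equation}\label{G1}
w^2(x,x)\prec\la,\qquad\ft(z)\prec\la^{-\eps}(1+y),
\end{equation}
and, when $y\le C$,
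\begin{gather}
\tr QG\prec\la^{-1/2+\eps},\qquad\|wQw\|_2\prec T_1,\qquad y^{1/2}\|wQw\|\prec T_1^2,\label{G2}\\
\q R\prec T_1,\qquad\q G\prec r^{1/3},\qquad\q Z_2\prec r^{1/4},\qquad\q X+\q Z+\q D\prec T_1^2y^{1/2}+r^{1/8},\label{G3}\\
\q S\prec\la^{1+C_0\eps}.\label{G4}
\end{gather}
Here $C_0=C_0(M)$, and $Q$ is $\Pi q\Pi$ or $Q[q]$ for any deterministic real $q$ with $|q|\le1$ and mean zero.
\end{defi}

Note that \eqref{G1} gives $\tr w^2\prec1$. Sections \ref{sec:WKB}--\ref{sec:long} prove the following.

\begin{prop}\label{prop:good}
If $V$ has covariance $R^2\,\mathrm{Id}$, then $H$ is good at scale $\eta_*$.
\end{prop}

A \emph{monomial of degree $P$ at scale $\eta$} is a product of $P$ entries $G(z_i)_{a_ib_i}$ with $z_i$ or $\bar z_i$ in some $\mathbb D_C(\eta)$. Its factors are called \emph{strands}, and the sign of a strand is that of $\im z_i$. When $\|H\|,y\le\la^9$ we have
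\begin{equation}\label{eq:w}
w_z^2\asymp\int_y^{\la^{10}}\im G(E+it)\,\frac{dt}t .
\end{equation}
Replace $w^2$ by this integral. Each quantity in \eqref{G1}--\eqref{G4} then becomes the norm of a matrix $Y$ for which $F_p=\Tr(Y^*Y)^p$ is a superposition, of total mass at most $\la^{Cp}$, of monomials of degree at most $Cp$. Also $\|Y\|^{2p}\le F_p\le\la^C\|Y\|^{2p}$. By Markov's inequality and \eqref{eq:extra} we get:

\begin{lem}\label{lem:transfer}
Let $H_s$, $s\in[0,1]$, be random matrices which are good at scale $\eta$ for $s\ge1/2$. Suppose there is $\nu>0$ such that $|\partial_s^m\E F(H_s)|\le C_{P,m}\la^{CP-\nu m}$ for all $m$ and all monomials $F$ of degree $P$ at scale $\eta$. Then $H_0$ is good at scale $\eta$.
\end{lem}

\section{WKB expansions and pairing of geodesics}\label{sec:WKB}

In polar coordinates on the universal cover $\wt X$, the metric is $ds^2+j^2d\theta^2$. For a geodesic segment $\gamma$, the value $j(\gamma)$ at its endpoint does not depend on the orientation. The function $u=\partial_sj/j$ satisfies $c\le u\le C$ for $s\ge t_*/2$. Its Riccati equation gives
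\begin{equation}\label{eq:ric}
\partial_s(j^2\partial_\theta u)=-j^2\partial_\theta(\text{curvature}),\qquad\text{hence}\qquad|\partial_\theta\log j|\le Cj .
\end{equation}

\subsection{Pairing}
Let $T_1\le\bar T\le T_0\log^2\la$. Consider \emph{configurations} $(\gamma_1,\dots,\gamma_P)$ of geodesic segments in $X$ with prescribed endpoints and signs, and with lengths in $[t_*/2,2\bar T]$. There are at most $e^{CP\bar T}$ of them. Given numbers $v_i=1+O(\la^{-\eps})$, set $\Theta(V)=\sum_i\pm v_i\int_{\gamma_i}V$.

In this subsection distances are measured in $SX/\pm1$, and \emph{extended} segments are prolonged by length $1$ at both ends. A configuration is \emph{paired} if
\begin{itemize}
\item[(i)] every point of every segment is within $\delta^4$ of an extended segment of the opposite sign;
\item[(ii)] the total lengths of the two signs differ by at most $1$.
\end{itemize}

\begin{lem}\label{lem:pair}
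\emph{(a)} For a configuration that is not paired, $\operatorname{Var}\Theta(V)\ge cR^2$.

\emph{(b)} Each paired configuration has an integer $\cN\ge1$ with the following property. After removing at most $C\cN$ arcs of total length at most $C\cN\log\la$, including all ends, the rest splits into pairs of arcs of opposite signs at distance at most $\la^{-1}$. A remaining point is at distance at least $\delta/2$ from all remaining points outside its own local branch and that of its partner.

\emph{(c)} For every $m$, $\ \sum_{\mathrm{paired}}\cN^m\prod_ij(\gamma_i)^{-1/2}\le C_{P,m}\delta^{-CP}$.
\end{lem}

By (a), if $a(V)$ is a polynomial of bounded degree and polynomial size, then $\E[e^{-i\Theta}a]=O(e^{-cR^2})$ for an unpaired configuration. Since $\bar T\ll R$, \emph{unpaired configurations contribute negligibly to all expectations below}.

\begin{proof}
1. If (ii) fails, then $|\Theta(1)|\ge1/2$. Suppose (i) fails at a point. Take an arc of length $t_*/2$ through it, and a function $0\le f\le1$ that equals $1$ on the arc, is supported in its $\delta^8$-neighbourhood in $X$, and has Lipschitz constant $\delta^{-8}$. Segments of the opposite sign cross this tube at angles at least $c\delta^4$. They contribute $O(\bar T\delta^4)$ to $\Theta(f)$, so $|\Theta(f)|\ge c$. A smooth spectral cutoff approximates $f$ uniformly within $C\delta^{-8}/R$ by an element of $\mathcal E_R$. Thus $\Theta$ has norm at least $c$ on $\mathcal E_R$, which proves (a).

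2. Cut the positive segments into \emph{slots} of length $\tau=c\log(1/\delta)$, the last ones possibly shorter. Here $c$ is so small that the flow for time $\tau$ expands distances by at most $\delta^{-1}$. Call a slot \emph{crowded} if it is within $\tau$ of an end, or if one of its points is within $\delta$ of another branch of the extended positive segments. Another branch means another segment, or the same segment at a time differing by at least $r_I$. Let $k\ge1$ be the number of crowded slots. We claim that
\begin{equation}\label{eq:crowd}
\sum_{\text{positive families with given }k}\ \prod j(\gamma_i)^{-1}\le C\delta^{-CP}\delta^{ck}.
\end{equation}

Order the positive points by segment and then by time. At least half of the interior crowded slots are close to an earlier branch, or at least half to a later one. Reversing all segments and their order, we may assume the former. Select $k'\ge c(k-CP)$ of them, with times on a common segment separated by $C\log(1/\delta)$. There are at most $(C\bar T)^{2k'}$ ways to specify these times and the earlier times up to a small constant.

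By \eqref{eq:ric}, the $(s,\theta)$ whose geodesic ends within $\delta$ of the lifted endpoint of $\gamma$ form a set of measure comparable to $\delta^2/j(\gamma)$. These sets are disjoint, and their geodesics stay $C\delta$-close to $\gamma$. At the cost of $(C\bar T\delta^{-2})^P$, we may therefore use independent uniform initial angles.

Let $t$ be a selected time. Fix the angles of the earlier segments and restrict $\theta$ to an interval of length $c/j(t)$. Suppose that $\gamma_\theta(t)$ is $C\delta$-close to the specified earlier arc for one such $\theta$. Then the two are nearly parallel on the whole interval. The point moves with normal speed $j(t)$. The arc is fixed, or moves with normal speed at most $(1-c')j(t)$, because $u\ge c$. So their signed distance in $X$ has derivative at least $c''j(t)$ in absolute value, and $\theta$ is confined to a subinterval of relative length $C\delta$. This subinterval can be divided into intervals of the kind required for the next selected time. Iterating gives probability at most $(C\delta)^{k'}$, and \eqref{eq:crowd} follows.

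3. Now let the configuration be paired. By (i), a point of an uncrowded slot has a negative branch within $\delta^4$. This branch stays within $2\delta^4$ until it ends or the run of uncrowded slots ends. Otherwise (i), applied to the negative branch, would produce a second positive branch within $\delta$.

After trimming bounded lengths, the uncrowded runs thus split into $O(k+P)$ arcs with negative partners. The partners are disjoint, again because the slots are uncrowded, and have the same lengths up to $O(1)$. By (ii), the rest of the negative family has length $O((k+P)\tau)$. Geodesics that stay close converge exponentially away from their ends. Trimming a further $C\log\la$ from each arc therefore gives (b) with $\cN=k+P$.

Cut the rest of the negative family into pieces of length at most $\tau$. By (i), each piece follows the continuation of a positive segment within $\delta^3$. The homotopy classes of the negative segments are thus determined by a list of $O(k+P)$ oriented arcs of positive geodesics, specified up to a small constant. So a positive family has at most $(C\bar T)^{C(k+P)}$ negative partners.

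Finally, let $\cN$ be the smaller of the two numbers obtained from the two signs, and use $\prod j^{-1/2}\le\prod_+j^{-1}+\prod_-j^{-1}$. As $T_0$ is a small power of $1/\delta$, the series $\sum_k(k+P)^m\delta^{ck}(C\bar T)^{Ck}$ is bounded. This proves (c).
\end{proof}

\subsection{The WKB expansion}
Let $\wt U(t)$ be the propagator of the lift of $H_V$. For $p,p'\in\wt X$ and $h=r_0$, we view $\kappa_{p'}\wt U(t)\kappa_p$ as an operator on $X$. A \emph{chain} is a product of boundedly many forward propagators $U$ and such operators, the latter with times $O(\log\la)$, applied to $U(t_*)\chi$. Let $t\le\bar T+t_*$ be its total time.

\begin{lem}\label{lem:WKB}
For every $N$ there is $k_0$ such that, up to $O_\prec(\la^{-N})$, the kernel of a chain at $(x,y)$ is
\begin{equation}\label{eq:WKB}
\frac\la{2\pi i}\sum_{\gamma:y\to x}\Big(\frac v{t\,j(\gamma)}\Big)^{1/2}e^{i\la|\gamma|^2/2t-iv\int_\gamma V}\sum_{k<k_0}a_{k,\gamma},\qquad v=|\gamma|/t .
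\end{equation}
The $a_{k,\gamma}$ are polynomials in $V$, supported where $v=1+O(\la^{-\eps})$. The term $a_{0,\gamma}$ is $\chi(\la v^2/2)$ times the product of the cutoffs $\kappa$, evaluated along $\gamma$ at their respective times. The term $a_{k,\gamma}$ is a finite sum of such products in which at most $2k$ cutoffs are replaced by derivatives $(r_0\nabla)^i\kappa$. Their coefficients are $O(\la^{-k/2})$ and do not depend on the other cutoffs or on their times.
\end{lem}

\begin{proof}
As in \cite{IV23}, we solve transport equations on $\wt X$ and sum over the sheets. Inserting one term of \eqref{eq:WKB} in the equation gives
\[
(\partial_t+v\partial_s)a_0=0,\qquad(\partial_t+v\partial_s)a_{k+1}=\la^{-1}\mathcal La_k,\qquad v=s/t .
\]
Here $\mathcal L$ is a second order operator in $\partial_s$ and $j^{-1}\partial_\theta$, whose coefficients are polynomials in $V$. Differentiating \eqref{eq:ric} and the Riccati equation shows inductively that $u$, $j^{-1}\partial_\theta\log j$, the lift of $V$ and its radial integral satisfy
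\[
|\partial_s^a\partial_\theta^if|\le C_{a,i}\la^{C\eps(1+a+i)}j^i .
\]
So do the coefficients of $\mathcal L$. The cutoffs satisfy the same relative bounds with an extra factor $r_0^{-a-i}$. Since $j$ increases along rays, transport preserves such bounds.

The data at time $t_*$ are given by (F2). Thus $a_k$ is a $k$-fold time integral involving at most $2k$ derivatives, and each order gains $\la^{-1+C\eps}r_0^{-2}\bar T\le\la^{-1/2}$. Leibniz' rule gives the stated structure.

The residual of the truncated series, summed over the sheets, is again of the form \eqref{eq:WKB}, with amplitudes $O(\la^{-k_0/2})$. By Lemma \ref{lem:pair}, applied to its even moments, it is pointwise $\prec\la^{C-k_0/2}$, and so are its first two derivatives. During a factor $\wt U$ we sum instead over the translates of the pieces cut out by $\kappa_p$. The same bound holds for this sum, on a ball of polynomial volume. Duhamel's formula and Sobolev embedding conclude the proof.
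\end{proof}

Let $\psi$ be smooth and supported in a unit interval of times at least $t_*$, with each derivative costing at most $\la^{2\eps}$. Integrate a term of \eqref{eq:WKB} without cutoffs against $\psi(t)e^{itE}$. By stationary phase the result is
\begin{equation}\label{eq:stat}
e^{-i\pi/4}\Big(\frac\la{2\pi v}\Big)^{1/2}k_E(\gamma)\big(\psi(|\gamma|/v)+O(\la^{-1+C\eps})\big),\qquad k_E(\gamma)=\frac{e^{i\la v|\gamma|-iv\int_\gamma V}}{j(\gamma)^{1/2}},
\end{equation}
where now $v=(2E/\la)^{1/2}$. The error is supported where $|\gamma|$ is within $O(1)$ of $\operatorname{supp}\psi$. For times $O(\log\la)$, \eqref{eq:stat} is the kernel of $\int\psi(t)e^{itE}\wt U(t)\,dt$, up to a negligible error.

\subsection{The initial scale}
\begin{lem}\label{lem:init}
$H$ satisfies \eqref{G1} at scale $1/T_0$, and is good at scale $1/T_1$.
\end{lem}

\begin{proof}
1. Let $y\le\la^{1/2}$. Split $G=i\int_0^\infty e^{it(z-H)}dt$ smoothly as $G_0+G_1+G_2$, at the times $\la^{-9/10}$ and $t_*$. By (F1) and (F2), $G_1(x,x)$ is negligible. Replacing $H$ by $H_*$ changes $G_0$ by $\la^{-9/5+\eps}$ in norm, hence by $\la^{1/5+\eps}$ pointwise. By (F4), $G_0(x,x)$ is then a constant $\varrho\,(i\pi+O(\la^{-\eps}))/\operatorname{Vol}(X)$, plus $O(\la^{1/3})$.

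In $G_2$ we may discard times above $T_0\log^2\la$. We take even moments, drop the unpaired configurations, and use \eqref{eq:stat} and Lemma \ref{lem:pair}(c). This gives
\begin{equation}\label{eq:long}
G_2(x,x')\prec\la^{1/2}\delta^{-C}.
\end{equation}
For $y\ge\la^{1/2}$ we have $|G|\le C|H_*-z|^{-1}$. With \eqref{eq:w} and (F4), this proves \eqref{G1}.

We also get $\tr(qG)\prec\la^{-1/2}\delta^{-C}$ for $q$ of mean zero. The same bound for $Q[q]$ follows from $H_*G=\Pi+zG-Q[V]G$ and (F4). From now on $c/T_1\le y\le C$. The other two bounds in \eqref{G2} follow from $\|w\|^2\le1/y$ and $\|w\|_2\prec1$.

2. Let $f\ge\mathbf 1_{[-1,1]}$ have smooth Fourier transform supported in $[-t_*,t_*]$. Then
\[
w^2\le C\sum_{|k|\le\la^{1/2}}(|k|+y)^{-1}f(H-E-k)+C\la^{-1/2}.
\]
By (F3) and \eqref{eq:fam}, $\|\sum A_\alpha w^2A_\alpha\|\prec T_1$. So $\q R\prec T_1$, and $\q X,\q Z,\q D\prec T_1$ by the Cauchy--Schwarz inequality. By \eqref{G1} and \eqref{eq:fam}, $\q G\prec(T_1r)^{1/2}$. The GOE indices contribute only $O(1/\varrho y)$ to $\q G$.

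3. We turn to $\q Z_2$. Energies at distance more than $\la^{2/3}$ from $E$ contribute $O(\la^{-1/4})$, because of the weight. At the other energies, (F3) gives
\[
\sum_iQ[q_i](G_0+G_1)Q[q_i]=2\pi i\int_0^\infty b_0(t)e^{it(z-H)}dt+O(r).
\]
The main term differs from $i\pi$ by a function of $H$ bounded by $C\min(1,r|H-z|)$. The GOE indices contribute $-\tr G-\varrho^{-1}G=-i\pi+O_\prec(\la^{-\eps})$. Together these give $\prec T_1r^{1/2}$.

For $G_2$, view $b$ as a multiplication operator on $L^2(X\times X)$. By step 2 and \eqref{eq:fam}, $\|b^{1/2}(w\otimes w)\|\prec T_1$. Since $\iint b\le Cr$, \eqref{eq:long} gives $\|w(b\circ G_2)w\|_2\prec T_1r^{1/2}\delta^{-C}$. Hence $\q Z_2\prec r^{1/4}$.

4. We have $w^2\le\la^{2\eps}|H_*-E-i|^{-1}$. Decomposing as in step 2, now for $H_*\otimes1+1\otimes H_*$, we bound $\q S$ by $\la^{C\eps}\int_{|t|\le t_*}\|\mathcal K_t\|\,dt$. Here the kernel of $\mathcal K_t$ is the square of that of $e^{-itH_*}\chi$. Schur's test gives $\|\mathcal K_t\|\le C\la^2$. For $|t|\ge\la^{-1+C\eps}$ the kernel is $(\la/t)^2e^{i\la d^2/t}$ times a symbol on the scale $|t|$. H\"ormander's $L^2$ bound for nondegenerate phases then gives $\|\mathcal K_t\|\le\la^{1+C\eps}/|t|$. This proves \eqref{G4}.
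\end{proof}

\section{Adding a GOE matrix}\label{sec:GOE}

In this section $H$ is any random matrix independent of $W$, and $H'=H+\sqrt\Gamma\,W$ with $0\le\Gamma\le1/T_1$.

\begin{prop}\label{prop:step}
Let $\eta_*\le\eta_0\le1/T_1$, let $H$ be good at scale $\eta_0$, and let $\Gamma\le\eta_0$. Then $H'$ is good at scale $\eta_0$. If $\Gamma\ge\eta_0/2$, it is good at scale $\eta_0/L$.
\end{prop}

We first prove some general inequalities. For $z=E+iy$ put $\eta=\max(y,\Gamma)$ and $n=\varrho\eta$, and assume $c\eta_*\le\eta\le CLy$. We write $w$ for the weight of $H$ at $E+i\eta$, and $G',w'$ for the resolvent and weight of $H'$ at $z$.

For an operator $S=\sum_a|a\rangle\otimes S_a$ with values in $\cH\otimes\mathcal K$, set
\[
\|S\|_\flat^2=\varrho^{-1}\Big\|\sum_aS_aS_a^*\Big\| .
\]
This does not increase when a contraction acts on $\cH$. If $\mathcal K=\cH$, we take the larger of the values for the two factors. Given a positive measure $\q m$ on pairs of energies $(E_1,E_2)$, let $\bw^2=\int w_1^2\otimes w_2^2\,d\q m$, and define $\bw'$ likewise.

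\begin{lem}\label{lem:GOE}
Suppose that $H$ satisfies \eqref{G1} at scale $\eta$. Then $\|w'w^{-1}\|^2\prec\eta/y$. There is $\zeta=\zeta(H)$ with $|\zeta-z|\le C\min(\eta,1)$ and $\im\zeta\ge\eta$ such that, for operators $Q,S,S_1,S_2$ independent of $W$,
\begin{align}
\tr Q(G'-G(\zeta))&\prec L^C\varrho^{-1}\|wQw\|,\label{a}\\
\|S_1^*(G'-G(\zeta))S_2\|&\prec L^C\Big(\frac{\|wS_1\|\|wS_2\|_\flat+\|wS_1\|_\flat\|wS_2\|}{\eta^{1/2}}+\frac{\|wS_1\|\|wS_2\|}n\Big),\label{b}\\
\|w'S\|&\prec\|wS\|+L^C\eta^{-1/2}\|wS\|_\flat .\label{c}
\end{align}
If $S$ takes values in $\cH\otimes\cH$ and $y\le C$, then, simultaneously for all vectors $u$,
\begin{equation}\label{d}
\|\bw'Su\|^2\prec\|\bw Su\|^2+L^C\q e\,\|\bw S\|\,\|u\|^2,
\end{equation}
where
\[
\q e^2=\sup_{x\in\mathbb R,\,i}\int\frac{d\q m}{|x-E_i|+\eta}\ \sup_{\operatorname{supp}\q m}\|(w_1\otimes w_2)S\|_\flat^2+\frac{\eta^2}\varrho\int\frac{\sup_\zeta\|S^*G(\zeta)\|^2}{(|E_1-E_2|+\eta)^3}\,d\q m .
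\]
In the last term $G(\zeta)$ is a vector of $\cH\otimes\cH$, and $\zeta$ ranges over the points within $C\eta$ of $E_1$ or $E_2$ with $|\im\zeta|\ge\eta/2$.
\end{lem}

\begin{proof}
We condition on $H$.

1. \emph{Weights.} Suppose a symmetric perturbation $\mathcal V$ satisfies $\|w_{E+it}\mathcal Vw_{E+it}\|\le1/2$. The Neumann series gives $\im(H+\mathcal V-E-it')^{-1}\le2w_{E+it}^2$ for all $t'\ge t$. By \eqref{eq:w},
\begin{equation}\label{eq:comp}
|H+\mathcal V-E-iy|^{-1}\le C(t/y)\log\la\;w_{E+it}^2,\qquad y\le t .
\end{equation}
For an independent copy $\dot W$ of $W$, \eqref{eq:NCK} and a variance computation give
\begin{equation}\label{eq:W}
\begin{gathered}
\|S_1^*\dot WS_2\|\prec\|S_1\|\|S_2\|_\flat+\|S_1\|_\flat\|S_2\|,\\
\|S_1^*\dot WS_2\|_2\prec\|S_1\|_\flat\|S_2\|_2,\qquad\tr Y\dot W\prec\varrho^{-1}\|Y\|_2 .
\end{gathered}
\end{equation}
In particular $\|w_{E+it}Ww_{E+it}\|\prec t^{-1/2}$. Taking $t=\la^a\eta$ in \eqref{eq:comp}, with $a>0$ arbitrary, proves the first claim.

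2. \emph{One resolvent.} The derivative of $G'$ in the direction $\dot W$ is $-\sqrt\Gamma G'\dot WG'$. So \eqref{eq:Pisier} and \eqref{eq:W} give \eqref{a} and \eqref{b} with $\E G'$ in place of $G(\zeta)$. Put $\mathfrak m=\E\tr G'$ and $\zeta=z+\Gamma\mathfrak m$. Then
\begin{equation}\label{eq:res}
G'=G(\zeta)-G(\zeta)(\sqrt\Gamma W+\Gamma\mathfrak m)G',
\end{equation}
and Gaussian integration by parts gives
\[
\E G'-G(\zeta)=\Gamma G(\zeta)\,\E\big[(\tr G'-\mathfrak m+\varrho^{-1}G')G'\big].
\]
The inner parenthesis is $\prec L^C/n$. If $\im\zeta\ge\eta$ and $\mathfrak m\prec1$, it follows that $\mathcal R=w^{-1}(\E G'-G(\zeta))w^{-1}$ satisfies
\begin{equation}\label{eq:mean}
\|\mathcal R\|\prec L^C/n,\qquad\|\mathcal R\|_2\prec L^C\eta^{1/2}/n,\qquad\tr|\mathcal R|\prec L^C/\varrho .
\end{equation}
For $y\le C$ this implies $\mathfrak m=i\pi+o(1)$. The two conditions hold when $y\ge\Gamma$. For $y<\Gamma$ they hold as long as $|\mathfrak m-i\pi|\le1$, hence for all our $y$ by continuity. This proves \eqref{a} and \eqref{b}.

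By step 1 and \eqref{eq:w}, for every $a>0$ we have w.o.p.
\begin{equation}\label{eq:split}
w'^2\le\la^aw^2+C\int_y^\eta\im G'(E+it)\frac{dt}t .
\end{equation}
Since $|G(\zeta)|\le Cw^2$, \eqref{c} follows from \eqref{b}.

3. \emph{Two resolvents: fluctuation.} By \eqref{eq:split} it suffices to treat $S^*\int G_1'\otimes G_2'\,d\q m\,S$, with $G_i'=G'(E_i\pm it_i)$ and $y\le t_i\le\eta$. Terms in which one factor is $w_i^2$ are simpler and are handled in the same way.

In an eigenbasis of $H'$, let $g_1(a)$ be the eigenvalues of $G_1'$. The derivative of the first factor is $-\sqrt\Gamma\sum\dot W_{ab}Y_{ab}$, with $Y_{ab}=\int g_1(a)g_1(b)S_a^*G_2'S_b\,d\q m$. By Minkowski's inequality,
\[
\Big(\sum_a\|Y_{ab}u\|^2\Big)^{1/2}\le(\varrho/y)^{1/2}\sup\|(w_1'\otimes w_2')S\|_\flat\int|g_1(b)|\,\|w_2'S_bu\|\,d\q m .
\]
We apply Cauchy--Schwarz to the integral and sum over $b$. This gives $\Gamma\varrho^{-1}\|\sum Y_{ab}^*Y_{ab}\|\prec L^C\q e^2\|\bw S\|^2$. The adjoint sum and the second factor are identical. So the fluctuation is $\prec L^C\q e\|\bw S\|$.

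4. \emph{Two resolvents: mean.} Write $G_i=G(\zeta_i)$. By \eqref{eq:res} and integration by parts,
\begin{align*}
\E\,G_1'YG_2'=G_1Y\E G_2'&+\Gamma G_1\E\big[\tr(G_1'YG_2')\,G_2'\big]\\
&+\Gamma G_1\E\big[(\tr G_1'-\mathfrak m_1+\varrho^{-1}G_1')G_1'YG_2'+\varrho^{-1}G_2'Y^\top G_1'G_2'\big].
\end{align*}
Call an operator \emph{admissible} if it equals $(w_1\otimes w_2)O(1)(w_1\otimes w_2)$ on $\cH\otimes\cH$. As functions of $Y$, the first term is admissible, and the second line is admissible with a factor $L^C/n$ to spare.

In the remaining term we replace the expectation of the product by the product of the expectations, and then $\E G_2'$ by $G_2$. The first error, tested against a matrix, is a covariance of two traces. By \eqref{eq:Pisier} and \eqref{eq:W} it is admissible with a factor $L^C/n^2$ to spare. The second error is admissible by \eqref{eq:mean}. What is left is the rank one operator
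\[
Y\mapsto\Gamma\,G_1G_2\,\tr(Y\E G_2'G_1').
\]
Put $d=|E_1-E_2|+\eta$. The resolvent identity, or Cauchy's formula if $\zeta_1$ and $\zeta_2$ are close, gives $\|S^*(G_1G_2)\|\le Cd^{-1}\sup\|S^*G(\zeta)\|$. Also
\[
\|w_1^{-1}G_1'G_2'w_2^{-1}\|_2^2\prec L^C\tr w_1^2w_2^2\prec L^C/d .
\]
By Cauchy--Schwarz in $\q m$, the rank one terms contribute at most $L^C\q e\|\bw S\|$. This proves \eqref{d}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
In both cases $\eta\ge c\eta_0$, so $n\ge c\la^{10\eps}$. Unprimed quantities refer to $H$ at points with imaginary part comparable to $\eta$. Whenever we replace a weight $w'$ by $w$ without using the lemma, we lose $(\eta/y)^{1/2}$.

1. The bounds on $\ft$ and $\tr QG$ follow from \eqref{a}. The bound on $w^2(x,x)$ follows from \eqref{c} with $S=\Pi\delta_x$. Taking $S=Qw$ in \eqref{c} gives
\[
y^{1/2}\|w'Qw'\|\prec\eta^{1/2}\|wQw\|+L^C\|wQw\|_2 .
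\]
Taking for $S$ the vector $Q$ in \eqref{d}, with $\q m$ a point mass, gives
\[
\|w'Qw'\|_2\prec\|wQw\|_2+L^Cn^{-1}\eta^{1/2}\|wQw\|+L^C\eta^{-1/2}|\tr QG| .
\]
The last two terms are $\prec\la^{-3\eps}$. This proves \eqref{G1} and \eqref{G2}. The same two arguments, for the column $(A_\alpha w)_\alpha$ and the map $c\mapsto\sum c_\alpha A_\alpha$, give
\[
\q R'\prec\q R+L^C\q G^2,\qquad\q G'\prec\q G+\la^{-\eps}.
\]
Here we used $\sum_\alpha|\tr A_\alpha G|^2\prec r^{-3}\la^{-1+2\eps}+\varrho^{-2}\eta^{-1}$.

2. The column $S=(A_\alpha w)_\alpha$ has $\|wS\|^2=\q R/\eta$ and $\|wS\|_\flat=\q G$. Put $\q f=L^C\q R^{1/2}\q G+\la^{-\eps}$. By \eqref{b}, replacing the inner resolvent $G'$ by $G(\zeta)$ changes $\q X'$ and $\q Z'$ by $\prec\q f$. The same holds for $\q Z_2'$. For this we use the $\|\cdot\|_2$ bounds in \eqref{eq:W} and \eqref{eq:mean}, together with $\|G'S\|_2^2\prec L^C\q R/\eta$ and $\q D\le\q R$.

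Now apply \eqref{c} to the left outer weight and replace the right one by $w$. For $\q X$ the $\flat$-norm is at most $(\q R/\eta)^{1/2}\q G$, and for $\q Z$ it is $\eta^{-1/2}\q Z_2$. For $\q Z_2$ we view the matrix as a vector. We obtain
\[
\q X'\prec(y/\eta)^{1/2}\q X+\q f,\qquad\q Z'\prec(y/\eta)^{1/2}\q Z+\q f+L^C\q Z_2,\qquad\q Z_2'\prec\q Z_2+\q f .
\]

3. Let $\q m$ be a point mass and $S=\Xi\bw$. Then $\|\bw S\|_\flat^2\le\q G^2\q R/\eta$ and $S^*G(\zeta)=w_1(\Xi G(\zeta))w_2$. The weights $w_1^2$ and $w_2^2$ differ by a factor at most $1+|E_1-E_2|/\eta$. Hence $\eta\q e\le C(\q R^{1/2}\q G+\q Z_2)$. Two applications of \eqref{d}, with an adjoint in between, give
\[
\|\bw'\Xi\bw'\|^2\prec\|\bw\Xi\bw'\|^2+L^C\q e\|\bw\Xi\bw\|\prec\|\bw\Xi\bw\|^2+L^C\q e^2 .
\]
So $\q D'\prec(y/\eta)\q D+\q f+L^C\q Z_2$. Since $\q f\prec r^{1/4}$, steps 1--3 prove \eqref{G3}.

4. Finally take $S=B^*$, and let $\q m$ be Lebesgue measure on $\{(E_1,2E-E_1):E_1\in J\}$. By \eqref{G1},
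\[
\|(w_1\otimes w_2)B^*\|_\flat^2\le(\varrho\eta)^{-1}\sup_{x,i}w_i^2(x,x)\prec\eta^{-1},\qquad\|BG(\zeta)\|\prec\la .
\]
Thus $\q e^2\prec\la$ and $\q S'\prec\q S+L^C\la$, which proves \eqref{G4}.
\end{proof}

\section{Removing the GOE matrix: short times}\label{sec:short}

Let $\cD=\frac12\E\,\partial_W^2$, acting on functions of $H$. Then $\partial_\Gamma\E F(H+\sqrt\Gamma W)=\E\,\cD F(H+\sqrt\Gamma W)$.

\begin{prop}\label{prop:short}
There is $\nu>0$, independent of $L$, with the following property. Let $T_1\le T\le T_0$, $0\le\Gamma\le\min(L/T,1/T_1)$, and let $F$ be a monomial of degree $P$ at scale $1/T$. Then
\[
|\E\,\cD^mF(H+\sqrt\Gamma W)|\le C_{P,m}\la^{CP}(T\la^{-\nu})^m .
\]
\end{prop}

We take $L\le\la^{\nu/2}$. Starting from Lemma \ref{lem:init}, we apply Proposition \ref{prop:step} and Lemma \ref{lem:transfer} to $H_s=H+\sqrt{s\eta_0}\,W$ a bounded number of times. This gives:

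\begin{cor}\label{cor:short}
For every covariance between $R^2/2$ and $R^2$, $H$ is good at scale $1/T_0$.
\end{cor}

Since $\partial_WG=-GWG$, the function $\cD^mF$ is a sum of \emph{diagrams}. In a diagram the ends of $m$ labelled \emph{chords} are placed in some order along the strands, and each chord carries the tensor
\[
\E\,W\otimes W=\varrho^{-1}\sum_{a,b}(e_{ab}\otimes e_{ab}+e_{ab}\otimes e_{ba}),\qquad e_{ab}=|a\rangle\langle b| .
\]
We call its two terms \emph{contractions}. We first show that a contraction between strands of opposite signs nearly expresses that the two strands follow the same geodesic for a logarithmic time.

\subsection{A geometric form of the chord}
Take $h=r_0$ and $\ell=C_1\log\la$. Let $\psi\in C_c^\infty(0,1)$ be real with $\int\psi^2=2\pi$. For a geodesic segment $\gamma$, lifted to a segment from $p$ to $p'$, and for $z,z_1,z_2\in\mathbb D_C(1/T_0)$, put
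\[
K_\gamma(z)=\int\psi(t-\ell)e^{itz}\kappa_{p'}\wt U(t)\kappa_p\,dt,\qquad
\mathbf K=\iint_{X^2}\sum_{\gamma:p\to p',\ |\gamma|\le2\ell}K_\gamma(z_1)\otimes\overline{K_\gamma(z_2)}\,dp\,dp' .
\]
By (F1), $K_\gamma(z)$ is localized well inside $I$ on both sides. For a tensor $\sum Y_i\otimes\overline{Y_i'}$, let $\|\cdot\|_{\rm cov}$ be the norm of its \emph{covariance} $\sum|Y_i\rangle\langle Y_i'|$, as an operator on Hilbert--Schmidt matrices.

\begin{lem}\label{lem:frame}
If $C_1=C_1(M)$ is large enough, then
\[
\mathbf K=\frac{\mathfrak c}\varrho\sum_{a,b}Ye_{ab}Y\otimes e_{ab}+\mathbf E,\qquad\|\mathbf E\|_{\rm cov}\le\la^{-\eps/2}\varrho^{-1},
\]
where $\mathfrak c=\frac1{2\pi}\int\psi(t-\ell)^2e^{it(z_1-\bar z_2)}dt$ and $Y=\int b_0(t)e^{it(E_1-H)}dt$.
\end{lem}

\begin{proof}
1. Parametrize $\gamma$ by its initial vector $\xi\in SX$ and its length $s$. The measure becomes $j(\gamma)\,ds\,d\xi$. Let $\ell'=C\log\la$ with $C$ large. Let $o$ be the point at distance $\ell'$ along $\xi$, and put
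\[
f_\xi(x)=\kappa_p(x)\,k_E(x,o)/k_E(p,o),\qquad B_\xi(x)=d(x,o)-\ell' .
\]
If $s\ge2\ell'$ and $\xi'=-\Phi^s\xi$, then on the supports of the cutoffs
\[
\kappa_{p'}(x)k_E(x,y)\kappa_p(y)=k_E(\gamma)f_{\xi'}(x)f_\xi(y),\qquad d(x,y)=s+B_{\xi'}(x)+B_\xi(y),
\]
with relative errors $O(\la^{-10})$. Indeed, the segment $[y,x]$ passes within $Ce^{-c\ell'}$ of the two points of $\gamma$ at distance $\ell'$ from its ends. Length and $\int V$ are additive when we cut a segment. The function $j$ is multiplicative, up to a factor equal to the sum of the curvatures of the two circles through the cut point. These curvatures converge exponentially with the radius.

2. We claim that for $|\sigma|\le\la^{2\eps}$ and $E=E_1$,
\[
Y_\sigma:=\frac\la{2\pi}\int_{SX}|e^{i\sigma B_\xi/v}f_\xi\rangle\langle e^{i\sigma B_\xi/v}f_\xi|\,d\xi=Y+O(\la^{-\eps}).
\]
Take real $\psi_1,\psi_2$ supported within $t_*$ of $3\ell'$, with $\int\psi_2=1$ and $\psi_1=1$ near $\operatorname{supp}\psi_2$. Let $U_i=\int\psi_i(t)e^{it(E+\sigma)}\wt U(t)\,dt$. We compute $\int\kappa_pU_1U_2^*\kappa_p\,dp$ in two ways. By the group law and (F3), it is $Y+O(\la^{-\eps})$. By \eqref{eq:stat} and polar coordinates around $p$, it is $Y_\sigma$ plus a kernel bounded by $\la^{C\eps}b(x,x')$. That kernel has norm $O(\la^{C\eps}r_0)$, which proves the claim.

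3. Keep only the main term of \eqref{eq:stat} in $K_\gamma$. Suppose $|E_1-E_2|\le\la^\eps$. We use $E=E_1$ for both factors, with the profiles $\psi_i(t)=\psi(t-\ell)e^{it(z_i-E)}$. The factor $|k_E(\gamma)|^2$ cancels the Jacobian $j(\gamma)$.

Expand the profiles in Fourier integrals. For fixed $s$, the kernel of the covariance is then a superposition of correlations between a function of $\xi$ and a function of $\Phi^s\xi$. Their $C^1$ norms are at most $\la^C$, with $C$ independent of $C_1$. We choose $C_1$ large and then $\eps_0$ small. By \eqref{eq:mix}, we may then treat $\xi$ and $\xi'$ as independent, with error $O(\la^{-5})$. Plancherel's formula in $s$ gives the covariance
\[
\frac1{4\pi^2\varrho}\int\widehat\psi_1(\sigma)\overline{\widehat\psi_2(\sigma)}\,Y_\sigma\otimes Y_\sigma\,d\sigma=\varrho^{-1}\big(\mathfrak c\,Y\otimes Y+O(\la^{-\eps})\big).
\]
In particular, the covariance is $O(1/\varrho)$ when $z_1=z_2$.

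Suppose now $|E_1-E_2|>\la^\eps$. There is an extra scalar factor $e^{i(v_1-v_2)(\la s-\int_\gamma V)}$. We have $(v_1-v_2)\int_\gamma V=O(\la^{-\eps})$, so dropping this term costs $O(\la^{-\eps}/\varrho)$, by Cauchy--Schwarz and the previous bound. After using \eqref{eq:mix}, the integral in $s$ is negligible by nonstationary phase. So is $\mathfrak c$.

4. The covariance of the error terms in \eqref{eq:stat} has kernel bounded by $\la^{-1+C\eps}b(x,x')b(y,y')+O(\la^{-5})$, again by \eqref{eq:mix}. Its norm is $O(\la^{-1+C\eps}r_0^2)$. Cauchy--Schwarz handles the cross terms.
\end{proof}

\subsection{Proof of Proposition \ref{prop:short}}
We first take $\Gamma=0$. We write each chord as a \emph{main} part plus a \emph{remainder}. The main part is the sum of two kinds of terms:
\begin{itemize}
\item a \emph{point insertion} $G\mapsto\pm i\pi G^2$ on a strand of sign $\pm$;
\item between strands of opposite signs, the tensor $\mathbf K$ plus the same tensor with its second factor transposed, which reverses $\gamma$.
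\end{itemize}
We fix $0<c_1\ll c_2\ll\beta_1$, and bound separately the terms with few and with many remainders.

\medskip
\textbf{Step 1: at most $c_2m$ remainders.}
Write each remainder as a full chord minus its main part, and expand the full chords in the eigenbasis of $H_*$. At a cost $\la^{Cc_2m}$, we are left with $P'\le P+2c_2m$ strands. They carry $m'\le m$ main parts, summed over all arrangements.

Suppose the right-hand basis vector of a strand lies outside the middle half of $I$. By (F1) and a Neumann series, this strand carries no $K_\gamma$ and is a bounded polynomial in $V$, up to errors of arbitrarily high order. We treat it as a coefficient. On the other strands we replace $H$ by $H_V$ and insert $U(t_*)\chi\cdot U(-t_*)\chi$ on the right. This adds a short strand of the opposite sign, which carries no chord.

Write resolvents as time integrals, and cut the total time of each strand at $\bar T=T\log^2\la$. Now fix the total times and the endpoints, at a cost $\la^{CP'}$, and apply Lemma \ref{lem:WKB}. Only paired configurations contribute.

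For a fixed configuration, the leading amplitudes give the factor
\[
\mathcal W=\int\mathbf 1_{\text{no two placements overlap}}\ d\mathfrak n^{\otimes m'},
\]
where $\mathfrak n$ is the following signed measure on placements. A point has density $-\pi$ per unit time. A pair of intervals $[s,s+t]$, $[s',s'+t']$ on strands of opposite signs, in either relative orientation, has density
\[
\psi(t-\ell)\,\psi(t'-\ell)\,b(\text{initial points})\,b(\text{final points}),
\]
computed on nearby lifts to $\wt X$.

Consider a pair of partner arcs from Lemma \ref{lem:pair}(b). Per unit length, the intervals have mass $(\int b_0)^2\int\psi^2+O(\la^{-\eps/2})=2\pi+O(\la^{-\eps/2})$. \emph{This cancels the mass $-2\pi$ of the points on the two arcs.} All other placements meet the removed set, and any interval has at most $C\cN\ell$ possible partner branches. Hence:
\begin{itemize}
\item the total mass of $\mathfrak n$ is $O(\cN^2\ell^2)$;
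\item its total variation is $O(\bar T\cN\ell)$;
\item the placements overlapping a given one have variation $O(\cN\ell^2)$.
\end{itemize}
Expand the indicator by inclusion--exclusion over graphs of overlaps. An isolated vertex gives $O(\cN^2\ell^2)$, and a component with $k\ge2$ vertices gives $\bar T\,O(\cN\ell^2)^k$. So
\[
|\mathcal W|\le C_m(\bar T^{1/2}\cN^2\ell^2)^m .
\]

In a WKB term of total order $k$, at most $2k$ chords are differentiated. We fix their placements, at a cost $C\bar T^2$ each, which the factor $\la^{-k/2}$ absorbs. The same expansion applies to the other chords, since a component attached to a fixed placement has no factor $\bar T$. By Lemma \ref{lem:pair}(c), the terms of Step 1 have expectation
\[
O\big(\la^{C(P+c_2m)}T^{2m/3}\big).
\]
This is acceptable because $c_2\ll\beta_1$.

\medskip
\textbf{Step 2: more than $c_2m$ remainders.}
These terms are bounded w.o.p., using only \eqref{G1}. Expand every $\mathbf K$ by Lemma \ref{lem:frame}. A contraction joins the four adjacent resolvents in two \emph{corners}.

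A remainder between opposite signs is a sum of tensors $-\mathbf E$, possibly with one factor transposed, and of \emph{defective} contractions. The latter have bounded operators in their corners, one of them being $1-Y$ or $1-\mathfrak c$. We have $\|w_{z_1}w_{z_2}\|^2\le CT/|z_1-\bar z_2|$, $|1-\mathfrak c|\le C\min(1,\ell|z_1-\bar z_2|)$ and $\|w_{z_1}(1-Y)\|\le C$. So a defective corner, multiplied by the two adjacent weights, has norm at most $C(T\ell)^{1/2}$ instead of $CT$.

For equal signs, one contraction of a chord with adjacent ends closes a loop $\tr G$. Together with the subtracted point insertion, it gives a point insertion with coefficient $\ft(z)$. All other contractions between equal signs are kept as they are.

\emph{Many tensors $\mathbf E$.} By the singular value decomposition of its covariance, a tensor with $\|\cdot\|_{\rm cov}\le a/\varrho$ equals $\E\,\mathcal A\otimes\mathcal A'$ for Gaussian matrices $\mathcal A,\mathcal A'$. By \eqref{eq:NCK}, both satisfy $\|w\mathcal Aw\|\prec(aT)^{1/2}$. Every contraction has $a=O(1)$, after a transposition if necessary. Write $G=w\,u\,w$ with $u$ unitary. A diagram with at least $c_1m$ tensors $\mathbf E$ is then $\prec T^{m+P}\la^{-\eps c_1m/2}$.

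\emph{Few tensors $\mathbf E$.} Otherwise we expand these tensors in the basis, at a cost $\la^{Cc_1m}$. Let $m_0$ be the number of contractions left. They join the resolvents into open paths and $f$ closed \emph{faces}, each face being a trace. Each contraction closes at most one face, so $f\le m_0$.

In a face we bound one corner in trace norm, using $\tr w^2\prec1$, and all other junctions in operator norm. A face with $k$ resolvents is then $\prec\varrho T^{k-1}$. The diagram is therefore
\[
\prec\la^{C(P+c_1m)}\,T^m\,(T/\varrho)^{m_0-f}.
\]
At least $c_2m/4$ remainders are of one of the following three kinds. In each case we improve this bound.
\begin{itemize}
\item Each insertion with coefficient $\ft$ gains $\la^{-\eps}$, since $\|\ft w^2\|\prec\la^{-\eps}T$.
\item Each defective corner gains at least $(\ell/T)^{1/4}$ on average. Indeed, a face containing one has at least two corners, so at least half of these corners can be bounded in operator norm.
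\item Suppose there are $m_1$ contractions between equal signs. Let $f_1$ be the number of faces with one corner. Let $f_2$ be the number of faces with two corners and resolvents of one sign only. These faces contain at least two resolvents, so they are divided differences of $\ft$. By Cauchy's estimates each gains $\la^{-\eps}$. Since there are $2m_0$ corners, at most $6(m_0-f)+3f_1$ of them lie on open paths or in faces with three or more corners. Hence $2m_1\le6(m_0-f)+4f_1+2f_2$, and the total gain is at least $\la^{-\eps m_1/3}$.
\end{itemize}
We take $c_1\ll c_2\beta_1$. This proves the proposition for $\Gamma=0$, with some exponent $\nu_0$.

\medskip
\textbf{Step 3: positive $\Gamma$.}
Consider superpositions of products of entries $G(z)_{ab}$ and factors $\ft(z)$. Give an entry the weight $T$, and give $\ft(z)$ the weight $\la^{-\eps/2}\min(1+|y|,\la^\eps)$. Let $|\!|\!|\cdot|\!|\!|$ be the weighted total mass of the coefficients. By Lemmas \ref{lem:init} and \ref{lem:GOE}, such an expression, evaluated at $H+\sqrt sW$ with $s\le\Gamma$, is bounded w.o.p.\ by a constant times its norm.

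A product of resolvents is a superposition of single resolvents of mass $O(T^C)$. This follows from the resolvent identity and from Cauchy's formula on circles of radius $\frac12\min(|y|,\la^\eps)$. Hence $\cD$ preserves our class of expressions, and
\[
\cD=\cD_0+\cD_1,\qquad\cD_0=\sum_i\pm i\pi\,\partial_{z_i},\qquad\cD_1=\sum_i\ft(z_i)\partial_{z_i}+(\text{terms with a factor }\varrho^{-1}),
\]
where $i$ runs over all factors. Up to constants depending on the degree, $\cD_0$ multiplies norms by $T$ and $\cD_1$ by $\la^{-\eps/4}$. Moreover $\cD_1$ raises the degree by at most one. The operator $e^{s\cD_0}$ moves each $z_i$ away from the real axis by $\pi s$, so it is bounded.

Iterating Duhamel's formula $k$ times gives
\[
e^{\Gamma\cD}F=F_1+\int_0^\Gamma e^{s\cD}F_{2,s}\,ds .
\]
Here $F_1$ is a superposition, of mass $\la^{Ck}$, of monomials of degree at most $P+k$, and $|\!|\!|F_{2,s}|\!|\!|\le CT^P\la^{-\eps k/4}$. Apply $\cD^m$, which commutes with $e^{s\cD}$, and take the expectation at $H$. The result is at most
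\[
C\la^{C(P+k)}(T\la^{-\nu_0})^m+CT^{P+m}\la^{-\eps k/4}.
\]
We conclude by taking $k=\lceil c\nu_0m\rceil$ with $c$ small.\qed

\section{Removing the GOE matrix: long times}\label{sec:long}

\subsection{A deterministic bound on diagrams}
Let $\cD_\Xi=\frac12\sum_\alpha\q s_\alpha\partial_{A_\alpha}^2$. Its diagrams are as before, with the tensor $\Xi$ on each chord.

\begin{lem}\label{lem:diag}
For every $a\in(0,1)$ there is $\nu(a)>0$ with the following property. Let $F$ be a monomial whose parameters satisfy $|\im z_i|\ge\eta\ge\la^{-1}$. For a real symmetric $H$, put $\hat A_{\alpha,i}=\eta^{1/2}w_{z_i}A_\alpha w_{z_i}$ and $u_i=w_{z_i}^{-2}G(z_i)$. Suppose that $\|\sum_\alpha\hat A_{\alpha,i}^2\|\le K$, with $K\ge1$, and that for all $i,i'$ the operators
\[
\sum_\alpha\q s_\alpha\hat A_{\alpha,i}u_i\hat A_{\alpha,i},\qquad
\sum_{\alpha,\alpha'}|\alpha'\rangle\langle\alpha|\otimes\hat A_{\alpha,i}u_i\hat A_{\alpha',i},\qquad
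\sum_\alpha\q s_\alpha\hat A_{\alpha,i}\otimes\hat A_{\alpha,i'}
\]
have norm at most $\la^{-a}$. Then $|\cD_\Xi^mF(H)|\le C_{P,m}\la^{P}(K\la^{-\nu}/\eta)^m$.
\end{lem}

\begin{proof}
After extracting a factor $\eta^{-m-P}$, each strand is a matrix element of a word in the letters $\hat A$, separated by contractions of $\cH$. Fix an integer $D\ge(32/a)^2$. Cut the strands into blocks of at most $D$ letters, with at most $2m/D$ cuts. Call a chord \emph{local} if its two ends lie in one block.

1. Suppose at least $m/2$ chords are local. Then at least $m/D$ blocks contain one. Join the strands into a single word by operators of rank one, and read it from right to left. Keep the index of each open chord in a separate copy of $\ell^2$.

The first end of a chord acts as the column $(\hat A_\alpha)_\alpha$, and the second as the row $(\q s_\alpha\hat A_\alpha)_\alpha$. Both have norm at most $K^{1/2}$. In a block with a local chord, some first end is immediately followed by a second end. Up to signs and identity factors, this pair acts as the first operator of the statement if the two ends belong to the same chord, and as the second one otherwise. So the diagram is at most $K^m\la^{-am/D}$.

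2. Otherwise, colour the blocks red and blue so that at least $m/4$ chords join different colours. A random colouring achieves this on average. Expand in a basis at all cuts. As $\dim\cH\le\la^2$, this costs at most $\la^{4m/D}$. Join the blue blocks into one word.

Consider a red block with $k$ chords going to the blue word. By the Erd\H os--Szekeres theorem, at least $\sqrt k\ge k/\sqrt D$ of them arrive in monotone order. Select these. Transposing the block if necessary, we may assume the order is increasing. In total at least $m/(4\sqrt D)$ chords are selected.

Write each other chord as $\E\,(\sum g_\alpha\hat A_\alpha)\otimes(\sum\q s_\alpha g_\alpha\hat A_\alpha)$, with its own Gaussian vector, and condition on these vectors. By \eqref{eq:NCK}, each such chord costs $K\la^{o(1)}$.

What remains is a matrix element on a tensor power of $\cH$, with one factor for the blue word and one for each red block. The order of the selected chords along the blue word is compatible with their order in every red block. So the operator is a product in which each selected chord acts as the third operator of the statement. The diagram is thus at most
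\[
(K\la^{o(1)})^m\la^{4m/D-am/(4\sqrt D)}\le K^m\la^{-3m/D}.
\]
We may take $\nu=a/D$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:good}}
Let $\eta_k=L^{-k}/T_0$. We prove by induction that $H$ is good at scale $\eta_k$ for every covariance between $R^2/2+k$ and $R^2$. The case $k=0$ is Corollary \ref{cor:short}. We stop as soon as $\eta_k\le\eta_*$, which takes a number of steps independent of $\la$.

Assume the claim for $k$, and put $\Gamma=\eta_k$. If the covariance of $V$ is at least $R^2/2+k+1$, then \eqref{eq:fam} allows us to write $V=V_b+\sqrt\Gamma\sum g_iq_i$ with independent Gaussian terms. Let $H_b=H_*+Q[V_b]$ and
\[
H_s=H_b+\mathcal V_s,\qquad\mathcal V_s=\sqrt{(1-s)\Gamma}\,\sum_ig_iQ[q_i]+\sqrt{s\Gamma}\,W .
\]
Then $H_0=H$, and
\begin{equation}\label{eq:der}
\partial_s^m\,\E[F(H_s)\mid H_b]=(-\Gamma)^m\,\E[\cD_\Xi^mF(H_s)\mid H_b].
\end{equation}
The induction hypothesis applies to $H_b$ and to $H_s-\sqrt{s\Gamma}W$. By Proposition \ref{prop:step}, $H_s$ is good at scale $\Gamma$ for all $s$, and at scale $\Gamma/L$ for $s\ge1/2$.

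Fix a domain $\mathbb D_C(\Gamma/L)$, and put $\eta_-=\Gamma/(CL)$ and $\vartheta=T_0^{-1/4}$. We shall show that for every $s$, w.o.p., $H_s$ satisfies the hypotheses of Lemma \ref{lem:diag} on this domain, with
\[
\eta=\eta_-,\qquad K=T_1^{C},\qquad\la^{-a}=\vartheta^{1/4}.
\]
The exponent $a$ does not depend on $T_1$ or $L$. So we may choose $\beta_1$ such that $KL\le\la^{\nu(a)/2}$. Then \eqref{eq:der} and Lemma \ref{lem:transfer} complete the induction.

For $\eta_-\le\eta\le\Gamma$, let $\Lambda(s,\eta)$ be the supremum of $(\eta/y)(\q X+\q Z+\q D)$ for $H_s$, over the points of the domain with $\eta\le y\le1$. We define it with the weights \eqref{eq:w}. By \eqref{G3},
\begin{equation}\label{eq:known}
\Lambda(s,\eta)\prec T_0^{-1/3}\qquad\text{if }\eta=\Gamma\text{ or }s\ge1/2 .
\end{equation}

\textbf{Step 1: concentration.}
We condition on $H_b$, discarding an event of negligible probability. Let $\mathcal O$ be the event that $\|w\mathcal V_sw\|\le1/2$ for the weights of $H_b$ at all points $E+iT_1^2\Gamma$ of the domain. It is convex in the Gaussian variables $(g_\alpha)$. It holds w.o.p., by \eqref{eq:NCK} and $\q R\prec T_1$.

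On $\mathcal O$, \eqref{eq:comp} bounds the weights of $H_s$ at all heights $y\ge\eta_-$ by $T_1^C$ times those of $H_b$ at height $\max(y,\Gamma)$. In particular $\q R\le T_1^C$ for $H_s$ and $\eta_-\le y\le1$. This gives the bound by $K$. The weights decrease with $y$, so the three operators of Lemma \ref{lem:diag} have norm at most $C\Lambda(s,\eta)+\eta T_1^C$. The second term accounts for strands with $y\ge1$.

For the weights of $H_b$ at height $\Gamma$ and real unit vectors $u,u'$,
\[
\Gamma\sum_\alpha\langle u,wA_\alpha wu'\rangle^2\le\q D+C/(\varrho\Gamma)\le\vartheta .
\]
Hence on $\mathcal O$ a unit variation of $(g_\alpha)$ changes $H_s$ by a matrix $\dot H$ with $\|w\dot Hw\|\le T_1^C\vartheta^{1/2}$, for the weights of $H_s$. It changes each resolvent, and each integral \eqref{eq:w}, by $w\,O(T_1^C\vartheta^{1/2})\,w$. So $\Lambda(s,\eta)$ has Lipschitz constant $T_1^C\vartheta^{1/2}\le\vartheta^{2/5}$ on $\mathcal O$. We extend it from $\mathcal O$ with the same constant and use Gaussian concentration. It follows that $\Lambda(s,\eta)$ is w.o.p.\ within $\vartheta^{1/3}$ of its conditional median.

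\textbf{Step 2: continuity in the scale.}
We show that these medians are at most $\vartheta^{1/3}$ for all $s$, by decreasing $\eta$ from $\Gamma$ to $\eta_-$ in steps of $\la^{-20}$. At $\eta=\Gamma$ this follows from \eqref{eq:known}. One step changes $\Lambda$ by less than $\vartheta$ on $\mathcal O$. So if the claim holds at one value of $\eta$, then by Step 1, $\Lambda(s,\eta)\le3\vartheta^{1/3}$ w.o.p.\ at the next value, for all $s$. Lemma \ref{lem:diag} then applies at that value.

Fix $p$ with $\la^{C/p}\le\vartheta^{-1/10}$. Let $F$ be the sum of the polynomials $F_p$ of Section \ref{sec:model} for the matrices defining $\Lambda$, over a fine grid of polynomial size. Then $F^{1/2p}$ and $\Lambda$ agree up to a factor $\la^{C/p}$ and an error $\la^{-1}$. By \eqref{eq:der} and Lemma \ref{lem:diag}, the $m$-th derivative of $\phi(s)=\E[F(H_s)\mid H_b]$ is at most $\la^{-2p}$ for a fixed large $m$. By \eqref{eq:known} we may assume $\phi(s_i)\le\la^C\vartheta^{2p}$ at the nodes of \eqref{eq:extra}. Hence $\phi(s)\le C\la^C\vartheta^{2p}$ for all $s$, and the medians are at most $\vartheta^{1/3}$.

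The exceptional probabilities do not accumulate, because Step 1 recovers them from the median each time. At $\eta=\eta_-$ we obtain the hypotheses of Lemma \ref{lem:diag}.\qed

\section{Proof of the main results}\label{sec:end}

\subsection{Proof of Proposition \ref{prop:one}}
Let $\Delta$ be the Laplacian of $e^{-2V/\la}g$. Multiplication by $e^{-V/\la}$ conjugates $-\Delta/2\la$ to $\widehat H=e^{V/\la}H_*e^{V/\la}$, and we work with $\widehat H$. Let $\mathcal F$ be its spectral subspace for the frequencies within $2\la^{1-2\eps}$ of $\la$.

By (F1), elements of $\mathcal F$ lie in $\cH$ and have $H$-spectrum well inside $J$, up to negligible errors. On $\mathcal F$ we have $\widehat H-H\Pi=O(\la^{-1+\eps})$. We use Proposition \ref{prop:good} at $y=\eta_*$. Let $\rho\ge\mathbf 1_{[0,1]}$ be a Schwartz function with compactly supported Fourier transform.

1. Let $\Psi\in\mathcal F\otimes\mathcal F$ have spectrum for $-\Delta\otimes1-1\otimes\Delta$ within $O(1)$ of $4\la E$. Put $\mathbf H=H\otimes1+1\otimes H$, so that $\|(\mathbf H-2E)\Psi\|\le\eta_*\|\Psi\|$. When the first factor has spectrum well inside $J$, the integral defining $\q S$ is at least $c(|\mathbf H-2E|+\eta_*)^{-1}$. Hence
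\[
\|B\Psi\|^2\le C\,\q S\,\eta_*\|\Psi\|^2\le\la^{C\eps}\|\Psi\|^2 .
\]
Let $u=e^{it\Delta}u_0$ with $u_0\in\mathcal F$. Then $u^2=B(u\otimes u)$, and the Fourier transform in time of $\rho\,u\otimes u$ is, at each point, a vector $\Psi$ of this kind. By Plancherel's formula, $\|\rho u^2\|_{L^2}^2\le\la^{C\eps}\|u_0\|^4$. This is the first half of $(\mathrm S_\la)$.

2. Apply \eqref{G2} to the functions $e_k$ with $k\le\la^2$, minus their means. Expanding in this basis, we get w.o.p.\ $\|w\Pi q\Pi w\|\le C\la^{1/2}\|q\|_{C^4}$ for all $q$ of mean zero. Let $\mu=\la^{1/40}$. If $u',u''\in\mathcal F$ have $\Delta$-spectrum in a common interval of length $C\mu^2$, it follows that
\[
|\langle qu',u''\rangle|\le C\la^{1/2}(\mu^2/\la+\eta_*)\|q\|_{C^4}\|u'\|\|u''\| .
\]
Let $v=e^{it\Delta}v_0$, with frequencies at most $\mu$. The spatial mean of $|v|^2$ is at most $C\|v_0\|^2$. The rest, $q(t)$, satisfies $\|q(t)\|_{C^4}\le C\mu^{12}\|v_0\|^2$ and has time frequencies at most $\mu^2$.

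Split $u$ into spectral clusters of width $\mu^2$. In $\int\rho(t)\langle q(t)u,u\rangle\,dt$, each cluster interacts with boundedly many others. So this integral is $O(\la^{-1/2+10\eps}\mu^{14})\|u_0\|^2\|v_0\|^2$. The prefactor tends to zero, which gives the second half of $(\mathrm S_\la)$.\qed

\subsection{Proof of Theorem \ref{th:main}}\label{sec:last}
1. We let $\la$ run over the positive integers. Choose integers $k(\la)\to\infty$ so slowly that, with $\beta(\la)=1/k(\la)$, we have $\la^{\beta(\la)}\to\infty$ and
\[
\la\ge\la_0(M,1/i,\beta(\la))
\]
for all integers $M,i\le k(\la)$ allowed in Proposition \ref{prop:one}. Put
\[
\sigma_k=\max\{\la^{-1/2}:\ \la^{\beta(\la)}\ge\la_k\}.
\]
Since $\beta(\la)\to0$, we have $\sigma_k=O(\la_k^{-\infty})=O(k^{-\infty})$.

2. Fix $M$ and $\eps=1/i\le\eps_0(M)$. Let $\varphi_\la$ be the projection of $\varphi$ to $\mathcal E_{\la^\eps}$, and let $R=\la^{\beta(\la)}$. For large $\la$, all modes in $\mathcal E_R$ have $\sigma_k\ge R/\la$. So we can write
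\[
\varphi_\la=\varphi^*-V_0/\la,
\]
where $V_0\in\mathcal E_R$ is centred, has covariance $R^2\,\mathrm{Id}$, and is independent of $\varphi^*$.

Condition on $\varphi^*$. Suppose there is $V_1\in\mathcal E_R$ with $\|V_1\|\le R^3$ and $\varphi^*-V_1/\la\in\mathcal M_\la(M,\eps)$. Then we apply Proposition \ref{prop:one} with this base metric and $V=V_0-V_1$. If there is no such $V_1$, then $\varphi_\la\notin\mathcal M_\la(M,\eps)$ w.o.p. In both cases,
\[
\mathbb P\big(\varphi_\la\in\mathcal M_\la(M,\eps)\text{ and }(\mathrm S_\la)\text{ fails for }g_{\varphi_\la}\big)\le\la^{-2}.
\]
By the Borel--Cantelli lemma, almost surely this happens for only finitely many $\la$, for every $M$ and $i$.

3. Suppose $g_\varphi$ has negative curvature. By Dolgopyat's theorem \cite{Do} (see also \cite{Li}), the correlations of $C^1$ functions under its geodesic flow are bounded by $Ce^{-ct}\|f_1\|_{C^1}\|f_2\|_{C^1}$. We have $\varphi-\varphi_\la=O(\la^{-\infty})$ in $C^\infty$. By Gr\"onwall's lemma there is therefore an integer $M$ such that, for each $\eps$, $\varphi_\la\in\mathcal M_\la(M,\eps)$ for all large $\la$.

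So $g_{\varphi_\la}$ has property $(\mathrm S_\la)$ for all large $\la$. The coefficients of the two Laplacians differ negligibly. By Duhamel's formula the same estimates hold for $g_\varphi$, with doubled constants, on the windows of radius $\la^{1-2\eps}$ and for frequencies of $v_0$ up to $\frac12\la^{1/40}$.

4. Let $N_2\le N_1$, and split $[N_1,2N_1]$ into $O(N_1^{2\eps})$ such windows. The triangle inequality gives $\|e^{it\Delta}u_0\|_{L^4}\le CN_1^{C\eps}\|u_0\|$, and likewise for $v_0$. If $N_2\ge N_1^{1/50}$, H\"older's inequality gives \eqref{eq:bil} with $s=100C\eps$.

If $N_2<N_1^{1/50}$, let $u_i$ be the part of $u=e^{it\Delta}u_0$ in the $i$-th window, and let $v=e^{it\Delta}v_0$. The time frequencies of the functions $\rho\,u_iv$ have bounded overlap. The second half of $(\mathrm S_\la)$, applied on each unit time interval, gives
\[
\|\rho\,uv\|_{L^2}^2\le C\sum_i\|\rho\,u_iv\|_{L^2}^2\le C\|u_0\|^2\|v_0\|^2 .
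\]
Bounded values of $N_1$ are covered by Sobolev embedding. Since $\eps$ is arbitrarily small and $M$ does not depend on it, the theorem follows.\qed

\end{document}
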